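# The heat trace expansion for fractional-order Dirichlet problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider operators $P=\operatorname{Op}(p(\xi))$ with a complex, strongly elliptic symbol that is homogeneous of degree $2a>0$, and their Dirichlet realizations $P_\Omega$ on bounded smooth sets $\Omega\subset\mathbb R^n$, $n\ge2$. It is shown that $\operatorname{Tr}e^{-tP_\Omega}$ has a complete asymptotic expansion for $t\to0$. Two terms were known for the fractional Laplacian $(-\Delta)^a$. All terms preceding $t^2$ are local, whereas the coefficient of $t^2$ is in general a nonlocal energy.

The second and third coefficients are computed explicitly. In the plane, the constant term equals $a^2\chi(\Omega)/6$ for every even symbol, where $\chi$ is the Euler characteristic. Thus the spectrum of $(-\Delta)^a$ determines the number of holes in a domain. For symbols that are not even there is a correction, expressed by the index in the principal transmission condition. The computation rests on a Wiener–Hopf factorization and an integration by parts formula, both of which need only that condition.

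## 1. Introduction

The heat trace of the Dirichlet Laplacian on a bounded smooth domain has a complete asymptotic expansion with geometric coefficients. In the plane it begins with
$$\frac{|\Omega|}{4\pi t}-\frac{|\partial\Omega|}{8\sqrt{\pi t}}+\frac{\chi(\Omega)}6 .$$
The third term was predicted by Kac [K66] and established by McKean and Singer [MS67]. Elliptic differential operators in general were treated by Seeley [S69] and Greiner [Gr71].

Much less is known for the restricted fractional Laplacian, the generator of a stable process killed on leaving $\Omega$. The first term is due to Blumenthal and Getoor [BG59]. The second was found by Bañuelos and Kulczycki [BK08], and was extended to Lipschitz domains in [BKS09] and to unimodal processes in [BS16]. Two-term formulas for eigenvalue sums and for the counting function were given by Frank and Geisinger [FG16] and Ivrii [I16]. To our knowledge no third term has been obtained when $n\ge2$; see [Z26, Sect. 1.5] for a recent account.

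We shall establish the complete expansion, for all strongly elliptic homogeneous symbols of positive order. No symmetry or positivity of the kernel is assumed. For $(-\Delta)^a$ in the plane, the expansion begins with
$$\operatorname{Tr}e^{-t(-\Delta)^a_\Omega}=C_0|\Omega|\,t^{-1/a}-C_1|\partial\Omega|\,t^{-1/(2a)}+\frac{a^2}{6}\chi(\Omega)+o(1).$$

There are two obstacles. The first is that $p(\xi)+\lambda$ falls outside the boundary calculus based on the full transmission condition, even when $p=|\xi|^{2a}$ with $0<a<1$. Here we use the idea of Grubb [G22]. The *principal* transmission condition holds automatically, and it suffices both for a Wiener–Hopf factorization in the manner of Eskin [E81] and for an integration by parts formula. We prove a version of that formula with a quadratic weight, and it produces the curvature term. The second obstacle is the singularity of $p$ at $\xi=0$, which lets distant parts of $\Omega$ interact. It is handled by a Taylor formula in which the scale of a frequency cutoff varies.

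Expansions of Szegő type for compressions of convolution operators with bounded symbols were studied by Widom [W60, W85] and Roccaforte [R84], who found a curvature term in that setting. Their hypotheses exclude the present symbols. Wiener–Hopf factorization with a large parameter is used for the magnitude operator in [GGL24]. Logarithmic and nonlocal heat coefficients are familiar from Grubb and Seeley [GS95].

*Plan of the paper:* Section 2 presents the results. Section 3 treats symbols that are smooth at the origin. In Section 4 the singularity is restored and the full expansion is proved. Section 5 contains the factorization, the integration by parts formula and the calculation of coefficients. Section 6 evaluates the constant term in the plane.

## 2. Presentation of the main results

We write $\mathcal Ff=\hat f=\int e^{-ix\cdot\xi}f\,dx$, $P=p(D)=\mathcal F^{-1}p\,\mathcal F$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The following is assumed throughout.

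**Assumption 2.1.** *The symbol $p(\xi)$ is $C^\infty$ for $\xi\ne0$, homogeneous of degree $m=2a>0$, and satisfies $\operatorname{Re}p(\xi)\ge c|\xi|^m$ with $c>0$. The set $\Omega\subset\mathbb R^n$, $n\ge 2$, is bounded and open with $C^\infty$ boundary.*

For open $U$, let $V(U)$ be the closure of $C_0^\infty(U)$ in $H^a(\mathbb R^n)$. For $\Omega$ and for halfspaces, it consists of the $H^a$-functions supported in $\overline U$. The Dirichlet realization $P_U$ is the m-sectorial operator in $L_2(U)$ defined by the form $(Pv,v')$ on $V(U)$. Bounded operators in $L_2(U)$ are extended by zero to $L_2(\mathbb R^n)$.

Our object is
$$Z(t)=\operatorname{Tr}e^{-tP_\Omega}.$$
By Lidskii's theorem it equals $\sum e^{-t\lambda_j}$, summed over the eigenvalues with algebraic multiplicities.

For $\nu\ne0$ set, with the principal logarithm,
$$\delta(\nu)=\tfrac1{2\pi i}\big(\log p(\nu)-\log p(-\nu)\big),\qquad \mu=a+\delta,\quad \mu'=a-\delta. \tag{2.1}$$
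Then $|\operatorname{Re}\delta|<\frac12$ and $p(-\nu)=e^{i\pi(m-2\mu)}p(\nu)$. This is the principal $\mu$-transmission condition of [G22].

The free heat kernel is $k_t=\mathcal F^{-1}e^{-tp}=t^{-n/m}k(t^{-1/m}\,\cdot)$, where $k=O(\langle x\rangle^{-n-m})$ and $\int k=1$.

On $\partial\Omega$, $\nu$ denotes the interior unit normal and $d\omega$ the surface measure. We denote by $\mathrm{II}$ the second fundamental form, positive on a ball, and set $\mathcal H=\operatorname{tr}\mathrm{II}$. The form $\mathrm{II}$ is applied to vectors in $\mathbb R^n$ through their tangential parts.

There are three questions to answer:

1. Does $Z(t)$ have an expansion to all orders?
2. What is the coefficient corresponding to the McKean–Singer term?
3. Where does the nonlocality of $P$ first show?

The first is answered in Section 4.3:

**Theorem 2.2.** *Let $\mathcal G=\{l+j/m\mid l,j\in\mathbb N_0\}\cap[2,\infty[$. There are constants $c_j$ and polynomials $\pi_\gamma$ such that for $t\to0$,*
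$$Z(t)\sim\sum_{0\le j<n+2m}c_j\,t^{(j-n)/m}+\sum_{\gamma\in\mathcal G}t^\gamma\,\pi_\gamma(\log t). \tag{2.2}$$
*Here $c_0=k(0)|\Omega|$. For $j\ge1$, $c_j$ is the integral over $\partial\Omega$ of a density determined by $p$ and a finite jet of $\partial\Omega$.*

By the Mellin transformation, it follows that $\operatorname{Tr}P_\Omega^{-z}$ extends meromorphically to $\mathbb C$ and is regular at $0$, with value $c_n$.

The second question is answered in Sections 5 and 6. Let $\Sigma=\{t_i>0,\ t_1+t_2+t_3=1\}$, with the measure $dt=dt_1dt_2$.

**Theorem 2.3.** *One has, as iterated integrals,*
$$c_1=-\int_{\partial\Omega}d\omega\int_0^1\frac{dt}t\int_{y\cdot\nu<0}|y\cdot\nu|\,k_t(y)k_{1-t}(-y)\,dy, \tag{2.3}$$
$$c_2=\frac12\int_{\partial\Omega}d\omega\int_\Sigma\frac{dt}{t_1t_2}\iint_{x\cdot\nu>0>y\cdot\nu}\big(\mathrm{II}(x,y)-\mathcal H\,(x\cdot\nu)(y\cdot\nu)\big)k_{t_1}(x)k_{t_2}(y)k_{t_3}(-x-y)\,dx\,dy. \tag{2.4}$$

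**Theorem 2.4.** *Let $n=2$ and $x^\perp=(-x_2,x_1)$. The constant term in (2.2) is*
$$c_2=\frac{\chi(\Omega)}6\Big(a^2-3\int_{\mathbb R^2}\delta(x^\perp)^2k(x)\,dx\Big). \tag{2.5}$$
*In particular, $c_2=a^2\chi(\Omega)/6$ when $p$ is even. If $p$ is even or $k>0$, then the spectrum of $P_\Omega$ determines $\chi(\Omega)$.*

For the third question, let $\eta\in C_0^\infty(\mathbb R^n)$ with $0\le\eta\le1$ and $\eta=1$ near $0$. Set
$$I(r)=\operatorname{Tr}\big(1_\Omega\,\eta(rD)P\big)^2.$$
This regularizes the divergent integral $\iint_{\Omega\times\Omega}K(x-y)K(y-x)\,dx\,dy$, where $K=\mathcal F^{-1}p$. We show in Section 4.3:

**Theorem 2.5.** *Let $2m\notin\mathbb N$. For $r\to0$, $I(r)$ is a finite linear combination of negative powers of $r$, plus a constant $\mathcal E(\Omega)$, plus $o(1)$. Moreover,*
$$Z(t)=\sum_{0\le j<n+2m}c_j\,t^{(j-n)/m}+\tfrac12\mathcal E(\Omega)\,t^2+o(t^2).$$

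**Example 2.6.** The kernel of $\eta(rD)P$ tends to $K$ locally uniformly off the origin. So if $\Omega_1$ and $\Omega_2$ have disjoint closures,
$$\mathcal E(\Omega_1\cup\Omega_2)=\mathcal E(\Omega_1)+\mathcal E(\Omega_2)+2\int_{\Omega_1}\int_{\Omega_2}K(x-y)K(y-x)\,dy\,dx.$$
For $(-\Delta)^a$ with $4a\notin\mathbb N$, $K$ is a nonzero multiple of $|x|^{-n-2a}$ off the origin. The coefficient of $t^2$ then depends on the relative position of the two sets, so the range of locality in Theorem 2.2 is optimal.

The proof has three steps. We first cut off $p$ near $0$ and expand the resulting trace by magnifying the boundary. We then put the low frequencies back; they enter through finitely many cyclic integrals at each order. Finally, we compute the coefficients from the halfspace problem and its first variation.

## 3. Symbols that are smooth at the origin

### 3.1 Locality estimates

Define
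$$s=(1-\eta)p,\qquad g=\eta p,\qquad \tilde g=-(\xi\cdot\nabla\eta)p,\qquad S=s(D).$$
Then $s\in S^m_{1,0}$ and $\tilde g\in C_0^\infty$. We fix a real even $\phi\in\mathcal S$ with $\hat\phi\in C_0^\infty$ and $\hat\phi=1$ on $\operatorname{supp}\eta$.

The values of $p$ lie in a sector $|\arg z|\le\vartheta_0<\pi/2$. Take $\vartheta_1\in\,]\pi/2,\pi-\vartheta_0[$, and let $\Lambda$ be the closed sector $1+\{|\arg z|\le\vartheta_1\}$. For $\lambda\in\Lambda$,
$$|((S+\lambda)v,v)|\ge c\|v\|_\lambda^2,\qquad\text{where } \|v\|_\lambda^2=\|v\|^2_{H^a}+|\lambda|\,\|v\|^2_{L_2}. \tag{3.1}$$
Let $\|\cdot\|_\lambda^*$ be the dual norm on $H^{-a}(\mathbb R^n)$. By the Lax–Milgram lemma, $R_U=(S_U+\lambda)^{-1}$ maps $H^{-a}(\mathbb R^n)$ into $V(U)$ with $\|R_Uf\|_\lambda\le C\|f\|^*_\lambda$.

For $0<\tau\le1$,
$$e^{-\tau S_U}=\frac1{2\pi i}\int_{\tau^{-1}\partial\Lambda}e^{\tau\lambda}R_U\,d\lambda. \tag{3.2}$$
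Thus resolvent estimates with a factor $|\lambda|^{-1}$ give semigroup estimates that are uniform in $\tau$.

In this section, $B_U$ stands for either $e^{-\tau S_U}$ or $e^{-\tau_1S_U}\tilde g(D)e^{-\tau_2S_U}$. The times lie in $]0,1]$, and all estimates are uniform in them.

**Lemma 3.1.** *The following holds for each $M\ge0$, uniformly in the open sets $U,U'$.*

$1^\circ$ $\|\langle x\rangle^MB_U\langle x\rangle^{-M}\|\le C$.

$2^\circ$ *If $U$ and $U'$ coincide in $\{|x|<L\}$, $L\ge1$, then $\|(B_U-B_{U'})\langle x\rangle^{-M}\|\le CL^{-M}$.*

$3^\circ$ *Let $f\in\mathcal S$ act by multiplication. The $j$-th singular value of $e^{-S_U}f$ is $O(j^{-M})$. In the situation of $2^\circ$, the trace norm of $(e^{-S_U}-e^{-S_{U'}})f$ is $O(L^{-M})$.*

*Proof.* Since $\tilde g(D)$ is bounded in the weighted $L_2$-spaces, it suffices to consider $B_U=e^{-\tau S_U}$.

For $1^\circ$ we use the Combes–Thomas argument. Let $w=\langle\varepsilon x\rangle^M\langle\varepsilon'x\rangle^{-M}$ with $0<\varepsilon'\le\varepsilon$. Multiplication by $w^{\pm1}$ preserves $V(U)$. By the pseudodifferential calculus, $wSw^{-1}-S$ has norm $O(\varepsilon)$ from $H^a$ to $H^{-a}$, uniformly in $\varepsilon'$. So (3.1) holds for $wSw^{-1}$ when $\varepsilon$ is small. Letting $\varepsilon'\to0$, we get
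$$\|\langle x\rangle^MR_Uf\|_\lambda\le C\|\langle x\rangle^Mf\|_\lambda^*. \tag{3.3}$$
Now $\|v\|_{L_2}\le|\lambda|^{-1/2}\|v\|_\lambda$ and $\|f\|^*_\lambda\le|\lambda|^{-1/2}\|f\|_{L_2}$, so (3.2) gives $1^\circ$.

For $2^\circ$, let $\zeta=\zeta_0(x/L)$, where $\zeta_0\in C_0^\infty(\{|x|<1\})$ equals $1$ near $0$. Multiplication by $\zeta$ maps each of $V(U)$, $V(U')$ into the other. With $v=R_Uf$ we therefore have $\zeta v=R_{U'}(\zeta f+[S,\zeta]v)$, that is,
$$R_Uf-R_{U'}f=(1-\zeta)v-R_{U'}\big((1-\zeta)f+[S,1-\zeta]v\big).$$
By (3.3), the $L_2$-norm of this is at most $CL^{-M}|\lambda|^{-1}\|\langle x\rangle^Mf\|_{L_2}$.

For $3^\circ$, let $U_L=U\cap\{|x|<L\}$. The embedding $V(U_L)\to L_2$ has singular values $O((j/L^n)^{-a/n})$. For any $N$, $e^{-S_{U_L}}$ is the product of $(S_{U_L}+1)^{-N}$ and a uniformly bounded operator. Its singular values are therefore $O((j/L^n)^{-Na/n})$. Taking $L=j^{1/(2n)}$ and using $2^\circ$, we get the first claim. The second follows by estimating the singular values with $j\le L$ by $2^\circ$, and the others by the first claim. $\square$

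### 3.2 Magnification of the boundary

Set
$$b(U,z)=\big(B_U\,\phi(\cdot-z),\phi\big),\qquad e(U)=\operatorname{Tr}(e^{-S_U}\phi),\qquad \Omega_{x,r}=(\Omega-x)/r.$$
Points in a thin two-sided collar of $\partial\Omega$ are written $x=\omega+d\,\nu(\omega)$ with $\omega\in\partial\Omega$.

**Proposition 3.2.** *There are smooth functions $b(\omega,u,z,r)$ and $e(\omega,u,r)$ of $\omega\in\partial\Omega$, $u\in\mathbb R$, $z\in\mathbb R^n$, $r\in[0,1]$, with the following properties.*

$1^\circ$ *On each of the sets $\pm u>0$, the functions $b-1_{u>0}\,b(\mathbb R^n,z)$ and $e-1_{u>0}\,e(\mathbb R^n)$ decrease rapidly in $(u,z)$, resp. $u$, with all derivatives. Their Taylor coefficients at $r=0$ depend on $\Omega$ only through finite jets of $\partial\Omega$ at $\omega$.*

$2^\circ$ *Up to an error $O(r^M\langle x\rangle^{-M}\langle z\rangle^{-M})$ for all $M$, $b(\Omega_{x,r},z)$ equals $b(\omega,d/r,z,r)$ in the collar, and $1_\Omega(x)b(\mathbb R^n,z)$ outside it. The analogous statement holds for $e$.*

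*Proof.* After a rotation, $\Omega$ is locally $\{x_n>\psi(x')\}$, with $\psi\in C_0^\infty(\mathbb R^{n-1})$ and $|\nabla\psi|\le\frac14$. For $\omega=(y,\psi(y))$ put
$$\psi_{y,r}(x')=\frac{\psi(y+rx')-\psi(y)}r,\qquad \Phi(x)=(x',x_n+\psi_{y,r}(x')),\qquad U_{y,r}=\Phi(\mathbb R^n_+).$$
These are also defined at $r=0$, by continuity. We define $b$ and $e$ by evaluation on $U_{y,r}-u\nu(\omega)$, and patch the local definitions by a partition of unity on $\partial\Omega$.

The point $u\nu$ has distance $\ge c|u|$ from $\partial U_{y,r}$. So Lemma 3.1 gives $2^\circ$, and also the decrease in $1^\circ$ without derivatives. It moreover shows that different charts give the same functions modulo $O(r^\infty)$.

It remains to prove smoothness, with derivatives bounded polynomially in $(u,z)$. Their rapid decrease then follows by interpolation on unit cubes.

The pullback $\Phi^*$ is unitary in $L_2$. It and its inverse are uniformly bounded in the weighted spaces in (3.3). The operator $\widetilde S=\Phi^*S(\Phi^*)^{-1}$ has the amplitude
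$$s(\xi'-\xi_nG,\ \xi_n),\qquad G=\int_0^1\nabla\psi\big(y+r(\sigma x'+(1-\sigma)\tilde x')\big)\,d\sigma, \tag{3.4}$$
where $x,\tilde x$ are the two space variables. A derivative of (3.4) of order $j$ in $(y,r)$ is a finite sum of amplitudes bounded in $S^m_{1,0}$, multiplied by monomials in $(x',\tilde x')$ of degree $\le j$. So it defines a bounded operator from $\langle x\rangle^{-M}H^a$ to $\langle x\rangle^{j-M}H^{-a}$.

The Dirichlet realization of $\widetilde S$ on $\mathbb R^n_+$ has a form domain independent of $(y,r)$. By the resolvent identity and (3.3), its resolvent is smooth in $(y,r)$ as an operator in $\bigcap_M\langle x\rangle^{-M}L_2$. Each derivative loses a finite weight and is $O(|\lambda|^{-1})$. By (3.2), the semigroup is smooth in the same sense, and so is $\Phi^*\tilde g(D)(\Phi^*)^{-1}$.

Furthermore, $\Phi^*\phi(\cdot-u\nu-z)$ is smooth in all parameters, with values in $\mathcal S$ and polynomial bounds. This proves the claim for $b$. The dependence on jets is seen from (3.4).

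The function $e$ is the trace of an operator family $T(y,u,r)$ that is smooth in operator norm. By Lemma 3.1, the singular values of $T$ decrease rapidly, uniformly. A first derivative of $T$ differs by $O(\varepsilon^N)$ from a finite difference quotient with $N+1$ nodes and step $\varepsilon$. Its singular value of number $(N+1)j$ is therefore $O(\varepsilon^{-1}j^{-M}+\varepsilon^N)$.

Taking $\varepsilon=1/j$ and iterating, we find that all derivatives of $T$ have rapidly decreasing singular values, with constants polynomial in $u$. Hence they are continuous in trace norm, and $T$ is smooth in trace norm. $\square$

Let $E_r(\tau)=e^{-\tau s(rD)_\Omega}$ and $e_\infty=e(\mathbb R^n)=(2\pi)^{-n}\int e^{-s}d\xi$. Since $\int\phi=1$, we have $\operatorname{Tr}E_r(1)=r^{-n}\int e(\Omega_{x,r})\,dx$. By Proposition 3.2,
$$\operatorname{Tr}E_r(1)=r^{-n}e_\infty|\Omega|+r^{1-n}\int_{\partial\Omega}\int_{\mathbb R}\big(e(\omega,u,r)-1_{u>0}e_\infty\big)\det(1-ru\,\mathrm{II})\,du\,d\omega+O(r^\infty). \tag{3.5}$$
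Taylor's formula now gives an expansion with local coefficients,
$$\operatorname{Tr}E_r(1)\sim\sum_{j\ge0}c_j(s)\,r^{j-n}. \tag{3.6}$$

## 4. The complete expansion

### 4.1 An expansion lemma

Let $\Gamma_l=\mathbb N_0+\{0,m,\dots,lm\}$. Denote by $\mathcal A_l$ the class of locally bounded measurable functions on $[0,\infty[$ with an expansion
$$F(R)\sim\sum_{\gamma\in\Gamma_l}R^{-\gamma}F_\gamma(\log R)\quad\text{for }R\to\infty,$$
where the $F_\gamma$ are polynomials. Clearly $\mathcal A_l\mathcal A_{l'}\subset\mathcal A_{l+l'}$. We need an elementary case of the singular asymptotics lemma of Brüning and Seeley [BS85].

**Lemma 4.1.** *If $F\in\mathcal A_l$ and $\varphi\in C^\infty([0,1])$, then $\int_0^1\varphi(\sigma)F(\sigma R)\,d\sigma$ is in $\mathcal A_l$. Each coefficient and remainder is estimated by a $C^N$-norm of $\varphi$ times finitely many of the corresponding bounds for $F$.*

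*Proof.* For a large integer $M$, write
$$F=1_{R\ge1}\sum_{\gamma\le M}R^{-\gamma}F_\gamma(\log R)+F^M,\qquad F^M=O(\langle R\rangle^{-M}).$$
Let $\varphi_j$ be the Taylor coefficients of $\varphi$ at $0$. The contribution from $F^M$ is
$$\sum_{j\le M-2}\varphi_jR^{-j-1}\int_0^\infty\rho^jF^M(\rho)\,d\rho+O(R^{-M}\log R).$$
The other terms are $R^{-\gamma}\int_{1/R}^1\varphi(\sigma)\sigma^{-\gamma}F_\gamma(\log\sigma+\log R)\,d\sigma$. Here we expand $\varphi$ to order $M$. The monomial $\sigma^j$ gives $R^{-\gamma}$ and $R^{-j-1}$, each multiplied by a polynomial in $\log R$. For the Taylor remainder, the integral can be extended to $[0,1]$ with an error $O(R^{-M})$. $\square$

### 4.2 Cyclic traces

For $N\ge1$, $\tau_i\in\,]0,1]$ and $g_i\in\{g,\tilde g\}$, consider
$$T(r)=\operatorname{Tr}\big(E_r(\tau_1)g_1(rD)\cdots E_r(\tau_N)g_N(rD)\big). \tag{4.1}$$
Covering $\Omega/r$ by unit cubes, we see that $1_\Omega\hat\phi(rD)$ has trace norm $O(1+r^{-n})$. Hence
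$$|T(r)|\le C(1+r^{-n})\quad\text{for all }r>0. \tag{4.2}$$

**Proposition 4.2.** *Suppose that $l$ of the $g_i$ equal $g$. For $r\to0$, $T(r)$ has an expansion in terms $r^\gamma(\log r)^j$ with $\gamma\in\mathbb Z+\{0,m,\dots,lm\}$ and $\gamma\ge-n$. The coefficients and remainders are bounded uniformly in the $\tau_i$.*

*If $N\le2$ and $l\le1$, only integer powers of $r$ occur, and the coefficients are local as in (3.6).*

*Proof.* We have $g_i=\hat\phi g_i\hat\phi$. The kernel of $\hat\phi(rD)E_r(\tau_i)\hat\phi(rD)$ at $(x,x+rz)$ is $r^{-n}b_i(\Omega_{x,r},z)$, where $b_i$ is formed from $B_U=e^{-\tau_iS_U}$. With $\check g_i=\mathcal F^{-1}g_i$ and $x_{N+1}=x_1$, it follows that
$$T(r)=r^{-nN}\iint\prod_{i=1}^Nb_i(\Omega_{x_i,r},z_i)\;\check g_i\Big(\frac{x_i-x_{i+1}}r+z_i\Big)\,dx\,dz. \tag{4.3}$$

For $N=1$ this is $r^{-n}\iint b(\Omega_{x,r},z)\check g_1(z)\,dz\,dx$, which is expanded as in (3.5). The case $N=2$, $l\le1$ reduces to this by the second choice of $B_U$. That proves the last assertion.

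Now let $N\ge2$. The function $\mathcal F^{-1}\tilde g$ is in $\mathcal S$. The function $\mathcal F^{-1}g=K-\mathcal F^{-1}s$ is smooth, and at infinity it is homogeneous of degree $-n-m$ modulo $\mathcal S$.

Insert Proposition 3.2 in (4.3), and Taylor expand each $b_i$ in its last variable. Up to an arbitrarily high power of $r$, we obtain a finite sum of integrals with $x$ in a compact set. We keep $z$ fixed. The estimates below decrease rapidly in $z$, since those for $b_i$ do and those for translates of $\check g_i$ grow polynomially.

Localize near a point $(x_1^0,\dots,x_N^0)$. Choose a chart centered at each $x_i^0$, using the same chart for coinciding points. If $x_i^0\in\partial\Omega$, take $d$ as the last coordinate. Let $y=(y_1,\dots,y_N)\in\mathbb R^{N'}$, $N'=nN$, denote the coordinates. Apart from a smooth cutoff and constants, the factors are of three kinds:

- $\partial_r^jb_i(\omega(y),L(y)/r,z_i,0)$, where $L(y)=y_{i,n}$;
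- $\check g_i(A(y)L(y)/r+z_i)$, where $L(y)=y_i-y_{i+1}$ and $A$ is a smooth invertible matrix;
- $\check g_i(v(y)/r+z_i)$, where $v$ is smooth and nonzero.

We use a sector decomposition, as in Hepp [H66]. Divide $\mathbb R^{N'}$ into finitely many simplicial cones, on each of which every component of every $L$ has a fixed sign. On such a cone write $y=\sum\rho_jv_j$ with $\rho_j\ge0$, and subdivide according to the order of the $\rho_j$. Taking the $v_j$ short and then the cutoff small, we may assume that the region is $1\ge\rho_1\ge\dots\ge\rho_{N'}\ge0$. Set $\rho_j=\sigma_1\cdots\sigma_j$ with $\sigma\in[0,1]^{N'}$. The Jacobian is a monomial.

If $j$ is the first index with $Lv_j\ne0$, then
$$L(y)=\sigma_1\cdots\sigma_j\,\big(Lv_j+\sigma_{j+1}Lv_{j+1}+\sigma_{j+1}\sigma_{j+2}Lv_{j+2}+\cdots\big).$$
By the sign condition, the parenthesis does not vanish on the closed cube.

Each factor therefore has the form $F(\sigma,\sigma_1\cdots\sigma_j/r)$ with $0\le j\le N'$. Here $F(\sigma,\cdot)$ lies in $\mathcal A_1$ if the factor comes from $g$, and in $\mathcal A_0$ otherwise. Its expansion has no logarithms, and it can be differentiated in $\sigma$ in a neighborhood of the cube.

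Cut off each factor in that neighborhood and expand it in a Fourier series in $\sigma$. The integral becomes a rapidly convergent sum of integrals
$$F_0(1/r)\int_{[0,1]^{N'}}\prod_{j=1}^{N'}\varphi_j(\sigma_j)F_j(\sigma_1\cdots\sigma_j/r)\,d\sigma .$$
Apply Lemma 4.1 successively in $\sigma_{N'},\dots,\sigma_1$. The result lies in $\mathcal A_l$ as a function of $1/r$. The estimates in the lemma allow us to sum the series and to integrate in $z$. Finally, exponents below $-n$ are excluded by (4.2). $\square$

### 4.3 The return to the homogeneous symbol

*Proof of Theorem 2.2.* Fix $t=h^m$. For bounded operators $Y$ in $L_2(\Omega)$, set $\mathcal Z(Y)=\operatorname{Tr}e^{-tP_\Omega-Y}$. This is an entire function of $Y$. Indeed, the trace norm of $e^{-\sigma P_\Omega}$ is bounded by a power of $1/\sigma$ for small $\sigma$, so the Duhamel series converges in trace norm.

For $r\ge h$, let $\tau=(h/r)^m$ and $Y_r=t\,1_\Omega\eta(rD)P1_\Omega$. Then
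$$Y_r=\tau\,1_\Omega g(rD)1_\Omega,\qquad \partial_rY_r=-\frac\tau r\,1_\Omega\tilde g(rD)1_\Omega,\qquad tP_\Omega-Y_r=\tau s(rD)_\Omega .$$
Consider the Taylor polynomial of $\mathcal Z$ at $-Y_r$, evaluated at $0$:
$$Z_J(r)=\sum_{N<J}\frac1{N!}\mathcal Z^{(N)}(-Y_r)[Y_r,\dots,Y_r].$$
It tends to $Z(t)$ for $r\to\infty$, since $\|Y_r\|\to0$. Its derivative telescopes:
$$\partial_rZ_J(r)=-\frac1{(J-1)!}\mathcal Z^{(J)}(-Y_r)[Y_r,\dots,Y_r,\partial_rY_r].$$
By Duhamel's formula and the cyclicity of the trace, we conclude that
$$Z(t)=Z_J(h)+\frac{(-1)^J}{(J-1)!}\int_h^\infty\Big(\frac hr\Big)^{Jm}T_J\big(r,(h/r)^m\big)\frac{dr}r. \tag{4.4}$$
Here $T_J(r,\tau)$ is an average of traces (4.1) with $J-1$ factors $g$, one factor $\tilde g$, and $\sum\tau_i=\tau$. Similarly, $Z_J(h)$ is a linear combination of $\operatorname{Tr}E_h(1)$ and averages of traces (4.1) with $r=h$ and $N<J$. So $Z_J(h)$ has an expansion by (3.6) and Proposition 4.2.

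Let $0<\beta<Jm$. Expand $T_J(r,\tau)$ by Proposition 4.2, keeping the terms with $\gamma\le\beta$. The remainder is $O(r^\beta)$ uniformly in $\tau$, and by (4.2) this holds for *all* $r>0$. After the substitution $r=h/\varepsilon$, the integral in (4.4) is
$$\int_0^1\varepsilon^{Jm-1}T_J(h/\varepsilon,\varepsilon^m)\,d\varepsilon .$$
Since $\beta<Jm$, each term of the expansion gives $h^\gamma$ times a polynomial in $\log h$, and the remainder gives $O(h^\beta)$.

As $J$ is arbitrary, $Z$ has a complete expansion. Its exponents $\gamma<Jm$ lie in $\mathbb Z+\{0,m,\dots,(J-1)m\}$.

Take $J=2$. The last assertion of Proposition 4.2 shows that the terms with $\gamma<2m$ are $c_jh^{j-n}$, with local $c_j$. If an exponent $\gamma\ge2m$ occurs, choose $J$ with $(J-1)m\le\gamma<Jm$. Then $\gamma=j+lm$ with $l\le J-1$, so $j\ge0$ and $\gamma/m\in\mathcal G$. This proves (2.2).

Finally, take $J=1$ and stop the integral in (4.4) at $r=h/\varepsilon_0$. The right-hand side is then the heat trace (3.6), at $r=h$, for the symbol $s_{\varepsilon_0}=(1-\eta(\cdot/\varepsilon_0))p$. Comparison of coefficients gives
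$$c_j-c_j(s_{\varepsilon_0})=O\Big(\int_0^{\varepsilon_0}\varepsilon^{m+n-j-1}d\varepsilon\Big)\to0\quad\text{for }\varepsilon_0\to0,\text{ when }j<n+m. \tag{4.5}$$
In particular, $c_0=k(0)|\Omega|$. $\square$

*Proof of Theorem 2.5.* Use (4.4) with $J=2$, and write
$$T_2(r,\tau)=\sum_{j<n+2m}T_{2,j}(\tau)r^{j-n}+\varrho(r,\tau).$$
Since $2m\notin\mathbb N$, we have $|\varrho|\le C\min(r^{2m+\epsilon},r^{2m-\epsilon})$ for some $\epsilon>0$. For $\tau\to0$, strong continuity of the semigroup gives
$$T_2(r,\tau)\to\operatorname{Tr}\big(1_\Omega g(rD)1_\Omega\tilde g(rD)\big)=-\tfrac12r^{2m+1}I'(r).$$
The expansion is uniform in $\tau$, so its coefficients and $\varrho$ converge too. Since $I(r)\to0$ for $r\to\infty$, integration gives the stated form of $I(r)$, with
$$\mathcal E(\Omega)=2\int_0^\infty r^{-2m-1}\varrho(r,0)\,dr.$$
By dominated convergence, $\varrho$ contributes $\frac12\mathcal E(\Omega)h^{2m}+o(h^{2m})$ to (4.4). All other contributions have expansions in integer powers of $h$. $\square$

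## 5. The boundary coefficients

Fix a boundary point, and choose coordinates in which it is $0$ and $\nu=(0,\dots,0,1)$. Let $\mu,\mu'$ be given by (2.1), and let $\theta=1_{x_n>0}$.

### 5.1 The factorization

For $\lambda\in\Lambda$ put $q=s+\lambda$ and $\ell=\nabla q/q$. Let $\Pi_\pm=\mathcal F1_{\pm x_n>0}\mathcal F^{-1}$ be the Cauchy projections in $\xi_n$. The next lemma adapts [G22, Sect. 4] and [E81, §6] to the nonhomogeneous symbol $q$.

**Lemma 5.1.** *There is a factorization $q=q_+q_-$ with smooth factors, where $q_+^{\pm1}$ and $q_-^{\pm1}$ extend holomorphically, with polynomial bounds, to $\operatorname{Im}\xi_n<0$ and $\operatorname{Im}\xi_n>0$, respectively. For each $\lambda$,*
$$|q_+|\asymp\langle\xi\rangle^{\operatorname{Re}\mu},\qquad |q_-|\asymp\langle\xi\rangle^{\operatorname{Re}\mu'}.$$
*Moreover, $\ell^\pm=\nabla q_\pm/q_\pm$ equals $\Pi_\pm\ell$, and uniformly in $\lambda$,*
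$$|\partial^\alpha\ell^\pm(\xi)|\le C_\alpha\langle\xi\rangle^{-1}\log(2+|\xi|). \tag{5.1}$$
*For large $|\xi'|$, the functions $\Pi_\pm\ell$ are also holomorphic in the disc $|\lambda|\le c|\xi'|^m$, and satisfy (5.1) there.*

*Proof.* If a function on $\mathbb R$ satisfies $|F(\sigma)|+\langle\sigma\rangle|F'(\sigma)|\le\langle\sigma\rangle^{-\beta}$ with $0<\beta\le1$, then
$$|\Pi_\pm F(\sigma)|\le C\langle\sigma\rangle^{-\beta}\log(2+|\sigma|). \tag{5.2}$$
This is seen by splitting the Cauchy integral at distance $\langle\sigma\rangle/2$ from the singularity. We apply it with $\sigma=\xi_n/\langle\xi'\rangle$.

Let $\kappa_0=\frac12(\log p(\nu)+\log p(-\nu))$ and
$$F=\log q-\mu\log(\langle\xi'\rangle+i\xi_n)-\mu'\log(\langle\xi'\rangle-i\xi_n)-\kappa_0 .$$
By (2.1), $F$ tends to $0$ at both ends of the $\xi_n$-axis. This is where the principal transmission condition enters.

For large $\pm\sigma$ we have $q=|\xi_n|^m\big(p(\xi'/|\xi_n|,\pm1)+\lambda|\xi_n|^{-m}\big)$. So $F$ satisfies the hypothesis of (5.2) with $\beta=\min(1,m)$, up to a constant independent of $\xi'$. Hence the $\Pi_\pm F$ are bounded, with bounded holomorphic extensions, and we can take
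$$q_+=(\langle\xi'\rangle+i\xi_n)^\mu e^{\Pi_+F},\qquad q_-=(\langle\xi'\rangle-i\xi_n)^{\mu'}e^{\kappa_0+\Pi_-F}.$$

The derivatives of $F$ of positive order are in $L_2(d\xi_n)$. So the factors are smooth, and $\ell^\pm$ lie in the two Hardy spaces. Their sum is $\ell$, hence $\ell^\pm=\Pi_\pm\ell$.

Finally, $|\partial^\alpha\ell|\le C_\alpha\langle\xi\rangle^{-1-|\alpha|}$ whenever $|q|\ge c\langle\xi\rangle^m$. This covers all the stated values of $\lambda$. Then (5.1) follows from (5.2) with $\beta=1$, applied to $\langle\xi'\rangle\partial^\alpha\ell$. $\square$

Write $Q=q(D)$ and $Q_\pm=q_\pm(D)$. These operators are bijections of $\mathcal S$. By the Paley–Wiener theorem, $Q_+$, $Q_-^*$ and their inverses preserve support in $\{x_n\ge0\}$. Likewise, $Q_-$, $Q_+^*$ and their inverses preserve support in $\{x_n\le0\}$.

### 5.2 Integration by parts with a quadratic weight

Let $U_r=U_{0,r}$ be as in Section 3.2, so that $U_0=\mathbb R^n_+$. At $r=0$, the $r$-derivative of $\Phi^*$ is the skew-symmetric operator
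$$X=\psi_2(x')\partial_n,\qquad \psi_2(x')=\tfrac12\mathrm{II}(x',x').$$

**Proposition 5.2.** *For $f\in\mathcal S$ one has, in $\mathcal S'$,*
$$R_{U_0}f=Q_+^{-1}\theta\,Q_-^{-1}f,\qquad \partial_rR_{U_r}f\big|_{r=0}=-Q_+^{-1}(X\theta)\,Q_-^{-1}f. \tag{5.3}$$
*Here $X\theta$ is the measure $\psi_2\,dx'$ on $\{x_n=0\}$.*

*Proof.* For $f,f'\in\mathcal S$, set
$$w=Q_-^{-1}f,\quad v=Q_+^{-1}\theta w,\qquad w'=(Q_+^*)^{-1}f',\quad v'=(Q_-^*)^{-1}\theta w'.$$
The functions $\theta w$ and $\theta w'$ are in $H^\sigma$ for all $\sigma<\frac12$. Since $|\operatorname{Re}\delta|<\frac12$, it follows that $v,v'\in V(\mathbb R^n_+)$. Moreover, $Qv-f=-Q_-(1-\theta)w$ vanishes on $\mathbb R^n_+$. Thus $v=R_{U_0}f$, and similarly $v'=R_{U_0}^*f'$.

Conjugating by $\Phi^*$ and differentiating as in Proposition 3.2, we find
$$\partial_r(R_{U_r}f,f')\big|_{r=0}=(Xf,v')+(v,Xf')-([X,Q]v,v').$$
So it remains to prove the integration by parts formula
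$$([X,Q]v,v')=(Xf,v')+(v,Xf')+\int_{x_n=0}\psi_2\,w\,\overline{w'}\,dx'. \tag{5.4}$$

Let $\theta_\varepsilon=\theta_1(x_n/\varepsilon)$, where $\theta_1$ is smooth, equal to $0$ on $]-\infty,0]$ and to $1$ on $[1,\infty[$. Define $v_\varepsilon,v_\varepsilon'\in\mathcal S$ by replacing $\theta$ with $\theta_\varepsilon$.

For $\varepsilon\to0$, $\theta_\varepsilon w\to\theta w$ in $H^\sigma$ for $\sigma<\frac12$, with any polynomial weight, and similarly for $w'$. By Lemma 5.1, $v_\varepsilon\to v$ and $v'_\varepsilon\to v'$ in the weighted $H^a$-spaces. So the left-hand side of (5.4) is the limit of
$$-(Qv_\varepsilon,Xv'_\varepsilon)-(Xv_\varepsilon,Q^*v'_\varepsilon).$$
Since $Qv_\varepsilon=f-Q_-(1-\theta_\varepsilon)w$, the first term equals
$$(Xf,v_\varepsilon')+\big((1-\theta_\varepsilon)w,\ (X+X_1)\theta_\varepsilon w'\big),\qquad X_1=Q_-^*X(Q_-^*)^{-1}-X.$$

Conjugation by $Q_-^*$ replaces $x_j$ by $x_j-i\overline{\ell_j^-}(D)$. By (5.1), $X_1$ is therefore a finite sum of monomials in $x'$ composed with Fourier multipliers that are $O(\log(2+|\xi|))$. It follows that $X_1\theta_\varepsilon w'\to X_1\theta w'$ in $L_2$. The limit is supported in $\{x_n\ge0\}$, so it is orthogonal to $(1-\theta)w$.

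In the term with $X$, only the derivative of $\theta_\varepsilon$ contributes in the limit, and $\int(1-\theta_\varepsilon)\theta_\varepsilon'\,dx_n=\frac12$. Thus
$$-(Qv_\varepsilon,Xv'_\varepsilon)\to(Xf,v')+\tfrac12\int_{x_n=0}\psi_2\,w\,\overline{w'}\,dx'.$$
The second term is treated in the same way, with $Q_+$ in place of $Q_-^*$. It gives $(v,Xf')$ and the other half of the boundary integral. $\square$

### 5.3 Calculation of the traces

*Proof of Theorem 2.3.* We first compute $c_1(s)$ and $c_2(s)$. By (3.5), their densities at the chosen boundary point are
$$\int\big(e(u,0)-1_{u>0}e_\infty\big)\,du,\qquad \int\Big(\partial_re(u,0)-u\mathcal H\,\big(e(u,0)-1_{u>0}e_\infty\big)\Big)du, \tag{5.5}$$
where $e(u,r)=\operatorname{Tr}(e^{-S_{U_r}}\phi_u)$ and $\phi_u=\phi(\cdot-u\nu)$.

*Step 1: Regularization.* The function $e(u,r)$ is the limit for $\varepsilon\to0$ of
$$\operatorname{Tr}\big(e^{-S_{U_r}}\phi_u\,\hat\phi(\varepsilon D)\big)=(2\pi)^{-n}\int\hat\phi(\varepsilon\xi)\,\mathcal F\big[e^{-S_{U_r}}(\phi_ue^{ix\cdot\xi})\big](\xi)\,d\xi. \tag{5.6}$$
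After conjugation by $\Phi^*$, the operator $\hat\phi(\varepsilon D)$ has an amplitude as in (3.4), bounded in $S^0_{1,0}$ uniformly in $\varepsilon$. The weights arising from $r$-derivatives are absorbed by $\phi_u$.

By the trace norm smoothness in the proof of Proposition 3.2, the second $r$-derivative of (5.6) is then bounded uniformly in $\varepsilon$. Hence the first $r$-derivatives converge as well.

*Step 2: Insertion of the factorization.* Let $\mathcal L[F]=\frac1{2\pi i}\int_{\partial\Lambda}e^\lambda F\,d\lambda$, and define
$$\Psi(\zeta)=(2\pi)^{-n}\int\mathcal L\Big[\frac1{q_+(\xi)q_-(\xi+\zeta)}\Big]d\xi .$$
To see that this converges, write
$$\frac1{q_+(\xi)q_-(\xi+\zeta)}=\frac1{q(\xi)}\exp\Big(-\int_0^1\zeta\cdot\ell^-(\xi+\sigma\zeta)\,d\sigma\Big).$$
The term $1/q$ gives $\mathcal L[1/q]=e^{-s}$. For bounded $\zeta$, the remainder and all its $\zeta$-derivatives are $O(\langle\xi\rangle^{-m-1}\log(2+|\xi|))$ by (5.1).

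For large $|\xi'|$, replace the part of $\partial\Lambda$ inside the disc $|\lambda|\le c|\xi'|^m$ by the left arc of its boundary. This gives a further factor $e^{-c'|\xi'|^m}$. So the integral converges with all $\zeta$-derivatives, and $\Psi$ is smooth.

For $\Theta=\theta$ or $\Theta=X\theta$, we have
$$\mathcal F\big[Q_+^{-1}\Theta Q_-^{-1}(\phi_ue^{ix\cdot\xi})\big](\xi)=\big\langle\Theta,\ q_+(\xi)^{-1}q_-(\xi+D)^{-1}\phi_u\big\rangle .$$
Put $F=\Psi(D)\phi$, which is in $\mathcal S$ since $\hat\phi\in C_0^\infty$. Then (5.3) and Step 1 give
$$e(u,0)=\int_{x_n>-u}F\,dx,\qquad \partial_re(u,0)=-\int\psi_2(x')F(x',-u)\,dx'.$$
Since $\hat\phi=1$ near $0$, we have $\hat F=\Psi$ near $0$. In particular, $\int F=\Psi(0)=e_\infty$. The densities (5.5) therefore equal
$$\int x_nF\,dx,\qquad \frac12\int\big(\mathcal Hx_n^2-\mathrm{II}(x',x')\big)F\,dx. \tag{5.7}$$

*Step 3: The moments.* We have $\int x_jF=i\partial_j\Psi(0)$ and $\int x_ix_jF=-\partial_i\partial_j\Psi(0)$. The second derivative involves
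$$(\ell_i^-\ell_j^--\partial_i\ell_j^-)/q=-\ell_i^+\ell_j^-/q-\partial_i(\ell_j^-/q),$$
where the last term integrates to zero. Thus
$$\int x_nF=\frac{-i}{(2\pi)^{n}}\int\mathcal L[\ell_n^-/q]\,d\xi,\qquad \int x_ix_jF=\frac1{(2\pi)^{n}}\int\mathcal L[\ell_i^+\ell_j^-/q]\,d\xi .$$
Now $1/q$ and $\ell$ are the Laplace transforms of $e^{-ts}$ and $N_t=e^{-ts}\nabla s$, and $\mathcal L$ is Laplace inversion at time $1$. So
$$\begin{aligned}\int x_nF&=\frac{-i}{(2\pi)^{n}}\int_0^1\!\!\int(\Pi_-N_{t,n})\,e^{-(1-t)s}\,d\xi\,dt,\\ \int x_ix_jF&=\frac1{(2\pi)^{n}}\int_\Sigma\!\int(\Pi_+N_{t_1,i})(\Pi_-N_{t_2,j})\,e^{-t_3s}\,d\xi\,dt.\end{aligned} \tag{5.8}$$
The absolute convergence of these integrals is verified in the next step.

*Step 4: Removal of the cutoff.* Take $s=s_\varepsilon$ as in (4.5), and fix $0<\sigma<\min(m,\frac12)$. Uniformly in $\varepsilon,t\le1$ and in $\nu$, we have $|e^{-ts}|\le Ce^{-ct|\xi|^m}$ and
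$$|N_t|\le Ct^{\sigma/m-1}|\xi|^{\sigma-1}e^{-ct|\xi|^m},\qquad \|N_t\|_{L_2(d\xi_n)}\le Ct^{\sigma/m-1}|\xi'|^{\sigma-1/2}e^{-ct|\xi'|^m}.$$
The $\xi_n$-integral in the second line of (5.8) is therefore dominated by
$$C(t_1t_2)^{\sigma/m-1}|\xi'|^{2\sigma-1}e^{-c|\xi'|^m}, \tag{5.9}$$
which is integrable since $n\ge2$.

The first line of (5.8) is dominated in the same way for $t\le\frac12$. For $t\ge\frac12$, use that $\Pi_-$ is bounded in $L_\rho(d\xi_n)$, with $\rho>1$ close to $1$. By Hölder's inequality we get the integrable bound $C(1-t)^{-(1-1/\rho)/m}e^{-c|\xi'|^m}$.

For each $\xi'\ne0$, $s_\varepsilon(\xi',\cdot)=p(\xi',\cdot)$ when $\varepsilon$ is small. By (4.5) and dominated convergence, $c_1$ and $c_2$ are thus given by (5.7)–(5.8) with $s$ replaced by $p$.

In that case $N_t=\mathcal F[ixk_t/t]$, where $xk_t\in L_2$ and $k_t\in L_1\cap L_2$. Parseval's formula now gives (2.3) and (2.4). $\square$

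## 6. The constant term in the plane

We write $x\wedge y=x_1y_2-x_2y_1$ for $x,y\in\mathbb R^2$. For linearly independent $x,y$,
$$\int_{\{\nu\in S^1:\ x\cdot\nu>0>y\cdot\nu\}}\big((x\cdot\nu^\perp)(y\cdot\nu^\perp)-(x\cdot\nu)(y\cdot\nu)\big)\,d\nu=|x\wedge y|. \tag{6.1}$$
Indeed, the integrand is the angular derivative of $(x\cdot\nu)(y\cdot\nu^\perp)$, and the formula follows by evaluation at the two ends of the arc.

*Proof of Theorem 2.4.* In the plane, $\mathcal H$ is the curvature and $\mathrm{II}(x,y)=\mathcal H\,(x\cdot\nu^\perp)(y\cdot\nu^\perp)$. The Gauss map of $\partial\Omega$ has degree $\chi(\Omega)$, so
$$\int_{\partial\Omega}\mathcal H\,f(\nu)\,d\omega=\chi(\Omega)\int_{S^1}f\,d\nu$$
for bounded Borel functions $f$. By (5.9) we may carry out the $\nu$-integration in (2.4) first. With (6.1), this gives
$$c_2=\frac{\chi(\Omega)}2\int_\Sigma\frac{W(t)}{t_1t_2}\,dt,\qquad W(t)=\iint|x\wedge y|\,k_{t_1}(x)k_{t_2}(y)k_{t_3}(-x-y)\,dx\,dy .$$

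The function $W$ is symmetric in $t_1,t_2,t_3$ and homogeneous of degree $0$. Since $t_1+t_2+t_3=1$, symmetrization replaces $1/(t_1t_2)$ by $1/(3t_1t_2t_3)$. Substitute $\rho_i=(t_i/t_3)^{1/m}$ for $i=1,2$. Then $dt/(t_1t_2t_3)=m^2d\rho/(\rho_1\rho_2)$, and by scaling,
$$c_2=\frac{m^2\chi(\Omega)}6\int_{\rho_1,\rho_2>0}\iint|x\wedge y|\,k(x)k(y)k(-\rho_1x-\rho_2y)\,dx\,dy\,d\rho .$$
Now use $z=-\rho_1x-\rho_2y$ as a variable, with $dz=|x\wedge y|\,d\rho$. We obtain
$$c_2=\frac{m^2\chi(\Omega)}6\,W_0,\qquad W_0=\iiint_{0\in\operatorname{conv}\{x,y,z\}}k(x)k(y)k(z)\,dx\,dy\,dz. \tag{6.2}$$
The same substitutions with $|k|$ in place of $k$ show that all these integrals converge absolutely.

For almost every triple whose convex hull does not contain $0$, exactly one of the three vectors has both of the others on its left. For the remaining triples, none has. Since $\int k=1$, it follows that
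$$W_0=1-3\int k(x)\,\varpi(x^\perp)^2\,dx,\qquad\text{where }\varpi(\nu)=\int_{y\cdot\nu>0}k(y)\,dy .$$
By Fourier inversion and Frullani's integral,
$$\varpi(\nu)=\frac12+\frac i{2\pi}\int_0^\infty\big(e^{-\sigma^mp(\nu)}-e^{-\sigma^mp(-\nu)}\big)\frac{d\sigma}\sigma=\frac12+\frac{\delta(\nu)}m .$$
Interchanging $x$ and $y$ shows that $\int k(x)\varpi(x^\perp)\,dx=\frac12$, that is, $\int k(x)\delta(x^\perp)\,dx=0$. Hence
$$W_0=\frac14-\frac3{m^2}\int\delta(x^\perp)^2k(x)\,dx,$$
and (6.2) becomes (2.5). If $p$ is even, then $W_0=\frac14$. If $k>0$, then $W_0>0$ by (6.2). In either case $c_2$ determines $\chi(\Omega)$. $\square$

The same angular integration applies to the fractional Laplacian in all dimensions.

**Corollary 6.1.** *For $P=(-\Delta)^a$, one has $c_2=\kappa_{n,a}\int_{\partial\Omega}\mathcal H\,d\omega$, where*
$$\kappa_{n,a}=\frac1{4\pi}\int_\Sigma\frac{dt}{t_1t_2}\iint|x_1y_2-x_2y_1|\,k_{t_1}(x)k_{t_2}(y)k_{t_3}(-x-y)\,dx\,dy .$$
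*For $0<a\le1$ this constant is positive, so the total mean curvature of $\partial\Omega$ is a spectral invariant.*

*Proof.* Diagonalize $\mathrm{II}$ in (2.4). Since $k_t$ is radial, the coefficient of each principal curvature can be averaged over the rotations in the plane spanned by $\nu$ and the principal direction. Then (6.1) gives the formula. When $a\le1$, $k_t>0$. $\square$

**Example 6.2.** For $a=1$, the inner integral equals $2(4\pi)^{-n/2}\sqrt{t_1t_2t_3}$. Hence $\kappa_{n,1}=\frac13(4\pi)^{-n/2}$, the value found in [MS67]. For $a=2$ and $n=2$, Theorem 2.4 gives the constant term $\frac23\chi(\Omega)$ for the clamped plate.

**Example 6.3.** Let $n=2$ and $P=(-\Delta)^{1/2}+\mathbf b\cdot\nabla$ with $\mathbf b\in\mathbb R^2$. Here
$$\delta(\nu)=\tfrac1\pi\operatorname{Arctan}(\mathbf b\cdot\nu)\ \text{ for }|\nu|=1,\qquad k(x)=\tfrac1{2\pi}\big(1+|x-\mathbf b|^2\big)^{-3/2}.$$
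The constant term is $C(\mathbf b)\chi(\Omega)$, where $C(0)=\frac1{24}$ and $0<C(\mathbf b)<\frac1{24}$ for $\mathbf b\ne0$. So the eigenvalues of this nonselfadjoint problem also determine the number of holes in a connected domain.

**Remark 6.4.** When $k\ge0$, $W_0$ is the probability that the origin lies in the triangle spanned by three independent samples of the stable law. The value $\frac14$ in the symmetric case is Wendel's [We62], and the identity $\varpi=\mu/m$ is Zolotarev's formula for the positivity parameter. Formulas (2.3) and (2.4) are then related to those for convex hulls of random walks in [SW61] and [BB63]. The proof above does not use this interpretation.
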